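\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{prop}{Proposition}[section]
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Ob}{\overline{\Omega}_+}
\allowdisplaybreaks

\title[A dimension-free condition for isoparametricity]{\textbf{A dimension-free condition for a minimal hypersurface to be isoparametric}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there is an absolute constant $K$ with the following property. If $M^n$ is a closed embedded minimal hypersurface of $S^{n+1}$ and the first $K$ power sums of its principal curvatures are constant, then $M^n$ is isoparametric. The constant does not depend on $n$, and nothing is assumed about the size of the scalar curvature or about the multiplicities.

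The criteria of Tang, Wei and Yan and of Tang and Yan require $n-1$ power sums. For embedded hypersurfaces, the strong version of Chern's conjecture says that one can take $K=2$.
\end{abstract}

\maketitle

\section{\textbf{Introduction}}

Let $M^n$ be a closed minimal hypersurface of the unit sphere $S^{n+1}$, with shape operator $A$ and principal curvatures $\lambda_1\geq\cdots\geq\lambda_n$. Put $f_k=\sum_i\lambda_i^k$. Then $f_1=0$, and the scalar curvature is $R_M=n(n-1)-S$, where $S=f_2$. The following problem goes back to \cite{Che68} and \cite{CdK70}.
\vspace{2mm}

\noindent
\textbf{Chern's conjecture.} In each dimension, the values of $S$ on closed minimal hypersurfaces with constant $S$ form a discrete set.
\vspace{2mm}

A hypersurface with constant principal curvatures is called isoparametric. By M\"unzner \cite{Mun80, Mun81}, it has $g=1,2,3,4$ or $6$ distinct principal curvatures. In the minimal case $S=(g-1)n$. The conjecture is usually studied in a sharper form.
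\vspace{2mm}

\noindent
\textbf{Chern's conjecture (strong version).} A closed minimal hypersurface of $S^{n+1}$ on which $f_2$ is constant is isoparametric.
\vspace{2mm}

Simons \cite{Sim68} showed that a nonzero constant $S$ is at least $n$, and Peng and Terng \cite{PT83} found a second gap above $n$. Recently Li, Xu, Xu and Zhao \cite{LXXZ26} proved that a constant $S>n$ exceeds $8n/5$, and Guan \cite{Gua26} obtained $S\geq 2n$ when $f_3$ is constant as well. For embedded hypersurfaces with constant $f_2$ and $f_3$, Tan, Tang, Xie and Yan proved that the set of values of $S$ is locally finite (see the accounts in \cite{Gua26, LXXZ26}).

The strong version is known for $n=3$, even without minimality.

\begin{thm}\emph{(\textbf{de Almeida and Brito \cite{dB90}, Chang \cite{Cha93, Cha93'}})}
A closed hypersurface of $S^4$ with constant $f_1$ and $f_2$ is isoparametric.
\end{thm}

For minimal hypersurfaces of dimension four, He, Xu and Zhao \cite{HXZ26} reached the same conclusion when $f_2$ and $f_3$ are constant. For constant $f_2$ and $f_4$, see \cite{DK26, GLLY26}. In arbitrary dimension there is the following criterion. It was proved in \cite{TWY20} when the principal curvatures are everywhere distinct, and in \cite{TY23} in general.

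\begin{thm}\emph{(\textbf{Tang, Wei and Yan \cite{TWY20}, Tang and Yan \cite{TY23}})}
A closed hypersurface $M^n$ $(n>3)$ of $S^{n+1}$ with $R_M\geq0$ and constant $f_1,\dots,f_{n-1}$ is isoparametric.
\end{thm}

Each of these rigidity theorems prescribes $n-1$ functions of the $n$ principal curvatures, so that only one is left free. The conjecture, in contrast, predicts that the number of conditions need not grow with $n$. Our main result confirms this prediction for embedded hypersurfaces.

\begin{thm}\label{main}
There is an integer $K$, independent of the dimension, with the following property. Let $M^n$ $(n\geq2)$ be a closed embedded minimal hypersurface of $S^{n+1}$. If $f_2,\dots,f_K$ are constant, then $M^n$ is isoparametric.
\end{thm}

Let $H_p(t)$ be the trace of the shape operator of the parallel hypersurface at distance $t$, at the point corresponding to $p\in M$. The coefficient of $t^k$ in $H_p(t)$ is $f_{k+1}$ plus a linear combination of lower power sums. Together with Newton's identities, this gives:

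\begin{cor}
For a closed embedded minimal hypersurface $M^n$ of $S^{n+1}$, the following conditions are equivalent:
\begin{enumerate}
\item[(a)] the first $K$ elementary symmetric functions of $\lambda_1,\dots,\lambda_n$ are constant;
\item[(b)] $H_p(t)-H_q(t)=O(t^K)$ as $t\to0$, for all $p,q\in M$;
\item[(c)] $M^n$ is isoparametric.
\end{enumerate}
If they hold, then $S\in\{0,n,2n,3n,5n\}$.
\end{cor}

\begin{rem}
Chern's conjecture itself is not proved here. Our argument is by contradiction and gives no numerical value for $K$. It uses both minimality and embeddedness.
\end{rem}

Let us describe the proof. The hypothesis says that the distance to $M$ behaves like an isoparametric function to high order along $M$. We apply the heat flow of the sphere to a function of this distance. The resulting function almost satisfies the isoparametric equations near $M$. An analytic continuation in the time variable, with constants independent of $n$, carries the equations from $M$ up to its focal points (Section 3). It follows that the two sides of $M$ are disc bundles, and that the focal points come in very narrow groups (Section 4). M\"unzner's topological theorem then leaves at most six groups, and an exact identity forces each of them to have width zero (Section 5). The estimates for the principal curvatures that are needed along the way are proved in Section 2.

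The fact that the heat flow preserves radial functions on an isoparametric tube is central to Savo's work \cite{Sav18}. Section 4 is a quantitative analogue of Wang's description of transnormal functions \cite{Wan87}.

\section{Two estimates for the principal curvatures}

From now on we suppose that Theorem \ref{main} is false. For every $K\geq 2$ we choose a counterexample $M=M_K$, and we let $K\to\infty$. By Newton's identities, $n>K$. By Frankel's theorem \cite{Fra66}, $M$ is connected, so it divides the sphere into two domains. Let $\nu$ be a unit normal, let $A=-\nabla\nu$, and let $\Omega_\pm$ be the domain into which $\pm\nu$ points. In Sections 2--4 either choice of $\nu$ is allowed.

Since $S\neq0$, we have $S\geq n$. Multiply the metric by $n+S$. The ambient space becomes a sphere $\Sp$ of curvature $c$, and \emph{all quantities will refer to the new metric}. Thus
\begin{equation}\label{norm}
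\sum_i(c+\lambda_i^2)=1,\qquad \sum_i\lambda_i=0,\qquad S\geq nc,\qquad c\to0 .
\end{equation}
Let $h_{ijk}$ and $h_{ijkl}$ be the components of $\nabla A$ and $\nabla^2A$ in a principal frame $e_1,\dots,e_n$. The identities of Simons \cite{Sim68} and Peng--Terng \cite{PT83} for constant $S$ give
\begin{equation}\label{SPT}
\begin{split}
|\nabla A|^2&=S(S-nc)\leq1,\\
|\nabla^2A|^2&=\big(S-(2n+3)c\big)|\nabla A|^2+3\sum_{i,j,k}(\lambda_i^2-2\lambda_i\lambda_j)h_{ijk}^2\leq10 .
\end{split}
\end{equation}

\noindent\textbf{Conventions.} We pass to subsequences freely. Assertions are meant for large $K$, uniformly in the points involved. \emph{Fixed} means independent of $K$. The positive constants $C,b,\gamma$, and those implied by $O$, $\lesssim$, $\asymp$, are fixed. A \emph{scale} is a sequence $L\to\infty$. Given a scale, a quantity is \emph{moderate} if it is $O(L^C)$ for some $C$, and \emph{negligible} if it is $O(L^{-N})$ for every fixed $N$. We write $x\approx y$ if $x-y$ is negligible. Tensors are measured in the operator norm $\|\cdot\|$, unless the Hilbert--Schmidt norm $|\cdot|$ is displayed. The dimension $n$ need not be moderate, so traces have to be estimated separately.
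\vspace{2mm}

For a polynomial $\psi$ put $\psi[x,y]=(\psi(x)-\psi(y))/(x-y)$ and $\psi[x,x]=\psi'(x)$. If $\deg\psi<K$ and $\Psi'=\psi$, then $\mathrm{tr}\,\Psi(A)$ is constant. Differentiating it twice gives the first formula below. The second is the Ricci identity.
\begin{equation}\label{hess}
\sum_i\psi(\lambda_i)h_{iikk}=-\sum_{i,j}\psi[\lambda_i,\lambda_j]h_{ijk}^2,\qquad
h_{iikk}-h_{kkii}=(\lambda_i-\lambda_k)(c+\lambda_i\lambda_k).
\end{equation}
Hence, for polynomials $\psi,\chi$ of degree less than $K$,
\begin{equation}\label{id}
\begin{split}
&\sum_{i,k}\psi(\lambda_i)\chi(\lambda_k)(\lambda_i-\lambda_k)(c+\lambda_i\lambda_k)\\
&\qquad+\sum_{i,j,k}\big(\psi[\lambda_i,\lambda_j]\chi(\lambda_k)-\chi[\lambda_i,\lambda_j]\psi(\lambda_k)\big)h_{ijk}^2=0 .
\end{split}
\end{equation}
The case $\psi=x^2$, $\chi=x$ is a standard tool in the second gap problem; see \cite{Gua26}.

The first estimate shows that the largest principal curvature has the same order of magnitude at all points.

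\begin{lem}\label{top}
Let $\Lambda=\max_M\lambda_1\geq\sqrt c$, and let $B\geq1$ be fixed. Call $\lambda_i$ \emph{remote} if $\lambda_i<-B\Lambda$. Suppose that
\begin{enumerate}
\item[(i)] $\sum_{\lambda_i\geq-B\Lambda}(c+\lambda_i^2)\gtrsim1$ on $M$;
\item[(ii)] either there are no remote principal curvatures, or there is a number $\Lambda'$ with $\varrho=\Lambda/\Lambda'\to0$ such that all of them equal $-\Lambda'(1+O(\varrho^N))$ for every fixed $N$.
\end{enumerate}
Then $\sum_{\lambda_i\geq\Lambda/3}\lambda_i^2\gtrsim1$ on $M$. In particular, $\lambda_1\geq\Lambda/3$ everywhere.
\end{lem}

\begin{proof}
Work at a point $p$ where $\lambda_1=\Lambda$, and put $a_j=\Lambda-\lambda_j$. Along the geodesic with initial velocity $e_k$, evaluate the nonnegative form $\Lambda-A$ on $e_1+s\sum_j y_je_j$, in a parallel frame. The second derivative at $s=0$ is nonnegative:
$$-h_{11kk}-4\sum_jh_{1jk}y_j+2\sum_ja_jy_j^2\geq0\quad\text{for all }y.$$
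So $h_{1jk}=0$ if $a_ja_k=0$, and $h_{11kk}\leq-2\sum_{a_j>0}h_{1jk}^2/a_j$. Let $\chi$ be a polynomial of fixed degree with all $\chi(\lambda_k)\geq0$, and let $v(x)=(\Lambda-x)^2\chi(x)$. Multiply the last inequality by $\chi(\lambda_k)$, sum over $k$ and use (\ref{hess}). This gives
\begin{align*}
\sum_k\chi(\lambda_k)a_k(c+\Lambda\lambda_k)
&\leq\sum_{a_ja_k>0}\Big(\chi[\lambda_j,\lambda_k]-\frac{\chi(\lambda_k)}{a_j}-\frac{\chi(\lambda_j)}{a_k}\Big)h_{1jk}^2\\
&=\sum_{a_ja_k>0}\frac{v[\lambda_j,\lambda_k]}{a_ja_k}h_{1jk}^2 .
\end{align*}
If all $v[\lambda_j,\lambda_k]\leq0$, then minimality yields
\begin{equation}\label{force}
\sum_k\chi(\lambda_k)a_k(c+\lambda_k^2)\leq\sum_k\big(1-v(\lambda_k)\big)\lambda_k .
\end{equation}

Let $\delta=1/(8+8B)$. Fix a polynomial $g$, positive on $[-B,1]$, with $\int_0^1(1-s)g(s)\,ds=1$ and $(1-s)g(s)\leq\delta$ on $[-B,1/2]$. Write
$$v_0(y)=\int_y^1(1-s)g(s)\,ds=(1-y)^2\chi_0(y).$$
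The polynomial $\chi_0$ is positive on $[-B,1]$. Put $E(x)=(1+x/\Lambda')^2$, or $E=1$ if nothing is remote, and
$$\chi(x)=\Lambda^{-2}\chi_0(x/\Lambda)E(x)+\big(v_0(-B)+1\big)\Lambda'^{-2}\big(1-E(x)\big).$$
As a function of $y=x/\Lambda\in[-B,1]$, the polynomial $\Lambda^2\chi$ tends to $\chi_0$ in $C^1$. Hence $\chi>0$ and $v$ decreases on this interval. Moreover $v(0)=1$, and $|v-1|\leq2\delta|y|$ for $-B\leq y\leq1/2$. On the interval spanned by the remote values, (ii) gives $\Lambda'^2\chi\to v_0(-B)+1$ and $\Lambda'^3\chi'\to0$. So $v$ decreases there too, and tends to $v_0(-B)+1$. Thus (\ref{force}) applies.

The remote terms on its left side are positive, and those on its right side add up to $O(1/\Lambda')$. Multiplying by $\Lambda$, we obtain
$$4\delta\sum_{-B\Lambda\leq\lambda_k\leq\Lambda/2}(c+\lambda_k^2)\leq2\delta\sum_{-B\Lambda\leq\lambda_k\leq\Lambda/2}\lambda_k^2+2\sum_{\lambda_k>\Lambda/2}\lambda_k^2+o(1).$$
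By (i) and $c\leq\Lambda^2$, it follows that $\sum_{\lambda_k>\Lambda/2}\lambda_k^2\geq b$ at $p$, for some $b$.

Take a continuous function $[-B,1]\to[0,1]$ equal to $0$ on $[-B,1/3]$ and to $1$ on $[1/2,1]$, and a fixed polynomial $P$ within $b/4$ of it. The sum $\sum_k\lambda_k^2P(\lambda_k/\Lambda)E(\lambda_k)$ is constant on $M$, and its remote part is $o(1)$. Hence $\sum_{\lambda_k\geq\Lambda/3}\lambda_k^2\geq b/2-o(1)$ everywhere.
\end{proof}

The second estimate shows that a narrow group of principal curvatures is in fact much narrower.

\begin{lem}\label{width}
Let $L$ be a scale and $\mathcal I$ a set of consecutive indices. Suppose that, everywhere on $M$, the set $\{\lambda_i:i\in\mathcal I\}$ has negligible diameter $w$, its distance from the other principal curvatures is at least $L^{-C}$, and $c+\lambda_i^2\geq L^{-C}$ for $i\in\mathcal I$. Let $p\in M$, and let $\chi$ be a polynomial of fixed degree with moderate coefficients such that $\chi(\lambda_i(p))\approx1$ for $i\in\mathcal I$. Then, at $p$,
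$$w^2\leq L^{C'}\delta,\qquad\text{where}\quad\delta=\sum_{k\notin\mathcal I}|\chi(\lambda_k)|+\max_{j,k\notin\mathcal I}|\chi[\lambda_j,\lambda_k]| .$$
\end{lem}

\begin{proof}
We may assume $\delta\leq1$. By (\ref{norm}), the cardinality of $\mathcal I$ is moderate. Let $e$ be a unit vector at $p$, and let $s>0$ be negligible with $s^2\geq\max_Mw$. Along the geodesic in the direction $e$ we have $A(s)=A+s\nabla_eA+O(s^2)$, by (\ref{SPT}). By first order perturbation theory, the eigenvalues of $A(s)$ with indices in $\mathcal I$ are, up to $O(L^Cs^2)$, those of the compression of $A+s\nabla_eA$ to $\mathrm{span}\{e_i:i\in\mathcal I\}$. They differ from one another by at most $s^2$. So the compression of $\nabla_eA$ is a multiple of the identity up to a negligible error. Since $e$ is arbitrary,
\begin{equation}\label{off}
\sum_{i,k\in\mathcal I,\ i\neq k}\ \sum_jh_{ijk}^2\approx0 .
\end{equation}

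Write $\chi_i=\chi(\lambda_i)$. With $\psi=x\chi$, identity (\ref{id}) becomes
$$\frac12\sum_{i,k}\chi_i\chi_k(\lambda_i-\lambda_k)^2(c+\lambda_i\lambda_k)
+\sum_{i,j,k}\chi_k\big(\chi_j+(\lambda_i-\lambda_k)\chi[\lambda_i,\lambda_j]\big)h_{ijk}^2=0 .$$
The first sum is at least $L^{-C}w^2-L^C\delta$. In the second sum, the coefficient of $h_{ijk}^2$ is symmetric in $i,j$. It is positive if $i,j,k\in\mathcal I$. It is $O(L^C\delta)$ if $k\notin\mathcal I$, or if both $i,j\notin\mathcal I$. If $i,k\in\mathcal I$ and $j\notin\mathcal I$, it equals $\chi_i\chi_k(\lambda_i-\lambda_k)/(\lambda_i-\lambda_j)+O(L^C\delta)$. After symmetrization in $i,k$ this is
$$-\frac{\chi_i\chi_k(\lambda_i-\lambda_k)^2}{2(\lambda_i-\lambda_j)(\lambda_k-\lambda_j)}+O(L^C\delta).$$
By (\ref{off}) and (\ref{SPT}), the second sum is therefore at least $-\varepsilon w^2-L^C\delta$ with $\varepsilon$ negligible. The lemma follows.
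\end{proof}

\section{An almost isoparametric function}

In this section and the next, $\nabla$ and $\Delta$ are the operators of $\Sp$. Put $\cs t=\cos(\sqrt c\,t)$, $\sn t=\sin(\sqrt c\,t)/\sqrt c$ and $\ct=\cs/\sn$. Define $\theta_i\in(0,\pi/\sqrt c)$ by $\ct\theta_i=\lambda_i$. The \emph{focal times} of $p\in M$ are the numbers in $\theta_i(p)+(\pi/\sqrt c)\mathbb Z$, counted with multiplicity. They are the zeros of
$$j_i(t)=\cs t-\lambda_i\sn t=\sn(\theta_i-t)/\sn\theta_i .$$
Let $\Lambda_+=\max\lambda_1$, $\Lambda_-=\max(-\lambda_n)$ and $\ct t_\pm=\Lambda_\pm$. If $0<\theta\leq\pi/(2\sqrt c)$ and $\lambda=\ct\theta$, then
\begin{equation}\label{size}
\frac{\pi}{4\max(\lambda,\sqrt c)}\leq\theta\leq\min\Big(\frac1\lambda,\frac{\pi}{2\sqrt c}\Big).
\end{equation}
In particular $t_\pm\geq\pi/4$. Between the two focal times of $p$ adjacent to $0$ we have
\begin{equation}\label{Hp}
H_p(t)=\sum_i\ct(\theta_i-t),\qquad H_p(0)=0,\qquad H_p'(t)=\sum_i\frac{c+\lambda_i^2}{j_i(t)^2}\geq\sum_i\frac{c+\lambda_i^2}{(1+|\lambda_it|)^2}.
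\end{equation}
Hence $|H_p(t)|\geq|t|/(1+|t|)$. For $0\leq t<t_+$ we also have $j_i(t)\geq(t_+-t)/t_+$, and likewise for $t<0$.

Let $d$ be the signed distance to $M$, positive on $\Omega_+$, and let $d_\pm=\max(\pm d,0)$. The normal exponential map is a diffeomorphism from $M\times(-t_-,t_+)$ onto $\{-t_-<d<t_+\}$ (cf.\ \cite{How99}). Indeed, if injectivity first failed at a distance $0<r<t_+$, two sheets of the parallel hypersurface would touch there with opposite normals. This would force $H_p(r)+H_q(r)\leq0$, contrary to (\ref{Hp}). On this tube $d$ is smooth and $\Delta d=-H_p(d)$, where $p$ is the nearest point of $M$. As usual, $\Delta d\leq-H_p(d)$ holds on all of $\Omega_+$ in the sense of distributions, and the reverse inequality holds on $\Omega_-$.

Fix $p_0\in M$ and put $H=H_{p_0}$. We call a scale $L$ \emph{admissible for $\nu$} if $\theta_1$ is moderate on $M$ and there is an interval $I=[\alpha,\beta]$ of moderate length, with $[-\frac12,\frac12]\subset I\subset(-t_-,t_+)$, such that
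\begin{equation}\label{adm}
H_p(t)\approx H(t)\quad\text{and}\quad tH(t)\geq bt^2\qquad(p\in M,\ t\in I),
\end{equation}
and one of the following holds:
\begin{enumerate}
\item[(a)] $\beta\approx\max d$;
\item[(b)] $\beta\geq L^\gamma$, $\Delta d\leq-bd$ on $\Omega_+$, and either $\alpha\leq-L^\gamma$ or $\alpha\approx\min d$.
\end{enumerate}
Note that $\max d\leq\max\theta_1$ is then moderate. In case (b), the interval $I$ may cover only a very thin part of $\Omega_+$.

\begin{prop}\label{heat}
Let $L$ be admissible for $\nu$. Then there are $\omega\asymp1$ and $U\in C^\infty(\Sp)$ with the following properties, where
$$W=|\nabla U|^2,\qquad\xi=\nabla U/|\nabla U|,\qquad Y=W\nabla W-\langle\nabla W,\nabla U\rangle\nabla U .$$
\begin{enumerate}
\item[(i)] $|\nabla^2U|$ is moderate, and so is $\|\nabla^kU\|$ for each fixed $k\geq0$.
\item[(ii)] $\Delta U+\omega U$, $|Y|$, $|\nabla Y|$ and $\dv Y$ are negligible on $\Ob$.
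\item[(iii)] On $M$ we have $|\nabla U|\asymp1$, $\xi\approx\nu$, $\nabla\xi|_{TM}\approx-A$ and $\dv\xi\approx0$.
\item[(iv)] If $D\subset\Omega_+$ is compact and $U\geq0$ on $\partial D$, then $\min_DU\approx\min_{\partial D}U$.
\end{enumerate}
\end{prop}

We begin with the one-dimensional model. Let $\mathcal L=\partial_t^2-H\partial_t$. Let $\omega$ be the first nonzero Neumann eigenvalue of $-\mathcal L$ on $I$, and let $\phi$ be an eigenfunction. By Sturm--Liouville theory $\phi$ is monotone and has one zero. We take it increasing.

\begin{lem}\label{phi}
We have $\omega\asymp1$, and $\phi$ can be normalized so that $\phi'(0)\asymp1$ and $\phi,\phi'$ are moderate.
\end{lem}

\begin{proof}
On $[-\frac14,\frac14]$ the function $H$ is bounded. Two test functions with disjoint supports there give $\omega\leq C$. Fix $R\geq1$ with $b^2R^2>4\omega$, and suppose $\beta>R$. The function $r=\phi'/\phi$ satisfies $r(\beta)=0$ and $r'=Hr-\omega-r^2$. At a point $t\geq R$ where $r=2\omega/(bt)$ we would have $r'>0$. Going backwards from $\beta$, we conclude that $\phi>0$ and $0\leq r\leq2\omega/(bt)$ on $[R,\beta]$. The same argument applies on $[\alpha,-R]$. So the zero of $\phi$ lies in $I_R=I\cap[-R,R]$. If we normalize by $\max_{I_R}|\phi|=1$, then $\phi$ and $\phi'$ are moderate.

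On $I_R$ we have $\phi''\geq-\omega$ for $t\geq0$ and $\phi''\leq\omega$ for $t\leq0$. Integrating from the endpoints gives $0\leq\phi'\leq C\omega$ on $I_R$, and hence $\omega\gtrsim1$. After passing to a subsequence, $\phi|_{I_R}$ converges to a nonzero monotone function. At a fixed distance from the endpoints of $I_R$, the function $H$ and its derivatives are bounded, so the limit solves the limiting equation. If its derivative vanished at $0$, then so would its second derivative by monotonicity, and its value by the equation. It would then be zero. Thus $\phi'(0)\gtrsim1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{heat}]
Extend $\phi$ by constants outside $I$, and let $P_\tau=e^{\tau\Delta}$. Put
$$T=1/L,\quad G=\{d\geq-\tfrac14\}\quad\text{in case (a)},$$
$$T=\tfrac8b\log(\max d),\quad G=\{|d|\leq L^{\gamma/2}\}\quad\text{in case (b)}.$$
In both cases $1/T$ and $e^{\omega T}$ are moderate. Let $v(\tau)=e^{\omega\tau}P_\tau(\phi\circ d)$. We shall repeatedly use that $\Delta f\leq g$, in the sense of distributions, implies $\partial_\tau P_\tau f\leq P_\tau g$.
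\vspace{2mm}

\emph{Step 1. We have $v(\tau)\approx\phi\circ d$ on $G$ for $0\leq\tau\leq2T$.}

The function $\phi\circ d$ is of class $C^{1,1}$. By (\ref{adm}), $(\Delta+\omega)(\phi\circ d)$ is negligible where $d\in I$, and it is moderate elsewhere. By Duhamel's formula it suffices to show that $\int_0^{2T}P_s\mathbf 1_{\{d\notin I\}}\,ds$ is negligible on $G$. There are three kinds of endpoints to consider.

First, the inequality $|H_p(t)|\geq|t|/(1+|t|)$ gives $\Delta d_\pm^{2k}\leq C_k$ for each fixed $k\geq2$. Hence
\begin{equation}\label{mom}
P_s(d_\pm^{2k})\leq d_\pm^{2k}+C_ks .
\end{equation}
By Chebyshev's inequality, this settles the endpoints of modulus at least $L^\gamma$ in case (b).

Next suppose that $\varepsilon=\max d-\beta$ is negligible. The function $\rho=\max d-d$ is subharmonic on $\Omega_+$. Choose a nondecreasing $C^{1,1}$ function $g:[0,\infty)\to[0,\varepsilon]$ which equals $\rho^2/2$ on $[0,\varepsilon]$, is constant on $[\frac13,\infty)$, and satisfies $g''\geq-C\varepsilon$. Then $\Delta g(\rho)\geq\mathbf 1_{\{d>\beta\}}-C\varepsilon$, so
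$$\int_0^{2T}P_s\mathbf 1_{\{d>\beta\}}\,ds\leq\varepsilon(1+2CT).$$
An endpoint $\alpha\approx\min d$ is treated in the same way.

Finally consider $\alpha$ in case (a). The functions $g_0=1$ and $g_k=\max(d_--\frac14,0)^{2k}$ satisfy $\Delta g_k\leq2k(2k-1)g_{k-1}$. So $P_sg_k\leq C_ks^k$ on $G$. This suffices, because $\alpha\leq-\frac12$ and $s\leq2/L$.
\vspace{2mm}

\emph{Step 2. Derivative bounds that do not involve the dimension.}

Let $X_\sigma$ run over the Killing fields $\sqrt c\,(x_i\partial_j-x_j\partial_i)$, $i<j$, of $\Sp\subset\mathbb R^{n+2}$. They commute with $\Delta=\sum X_\sigma^2$, and $\langle\nabla f,\nabla g\rangle=\sum X_\sigma f\,X_\sigma g$. Write $X^kf$ for the array $(X_{\sigma_1}\cdots X_{\sigma_k}f)$, and $|X^kf|$ for its Euclidean norm. The $k$-th derivative of $s\mapsto P_s\big((P_{\tau-s}f)^2\big)$ is $2^kP_s|X^kP_{\tau-s}f|^2\geq0$. Taylor's formula therefore gives
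\begin{equation*}
|X^kP_\tau f|^2\leq k!\,(2\tau)^{-k}\sup f^2 .
\end{equation*}
This is the semigroup argument of Bakry and Ledoux; see \cite{BGL14}.

Fix $\zeta\in C_c^\infty(0,1)$ with integral $1$, and set
$$V(\tau)=\int_0^1\zeta(r)\,v(\tau+rT)\,dr,\qquad U=V(T).$$
Then $\partial_\tau V=(\Delta+\omega)V$, and $V(\tau)\approx\phi\circ d$ on $G$ for $0\leq\tau\leq T$. Integration by parts in $r$ shows that $\Delta^lV(0)$ is moderate for each fixed $l$. Consequently
\begin{equation}\label{bern}
|X^k\Delta^lV(\tau)|\leq L^{C_l}\sqrt{k!/T^k}\qquad\text{for all }k\geq0\text{ and }\tau\in[T/2,T].
\end{equation}
Every unit speed geodesic is an orbit of a combination of the $X_\sigma$ with a unit coefficient vector. So (\ref{bern}) bounds the symmetrized covariant derivatives of $U$, and by the Ricci identities it bounds each $\|\nabla^kU\|$. By Bochner's formula and $nc\leq 1$, it also bounds $|\nabla^2U|$. This proves (i).

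By an \emph{expression} we mean a function $Z(\tau,x)$, $\tau\in[T/2,T]$, obtained from $V$ by a fixed finite sequence of products, linear combinations with bounded coefficients, and applications of $\Delta$. Its \emph{model} $z(t)$ is obtained by the same operations from $\phi$, with $\mathcal L$ in place of $\Delta$. Since $2\langle\nabla f,\nabla g\rangle=\Delta(fg)-f\Delta g-g\Delta f$, the function $\langle\nabla Z_1,\nabla Z_2\rangle$ is an expression, with model $z_1'z_2'$.

By the product rule, an expression is a linear combination of complete contractions of arrays $X^k\Delta^lV$, in which every contracted pair of indices joins two \emph{different} factors. By the Cauchy--Schwarz inequality, such a contraction is bounded by the product of the norms of its factors. Hence all expressions, and their derivatives of any fixed order, are moderate.
\vspace{2mm}

\emph{Step 3. An expression with model zero is negligible on $G$.}

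Let $[\alpha',\beta']=I\cap d(G)$ and $G_q=\{\alpha'+L^{-q}\leq d\leq\beta'-L^{-q}\}$. On the corresponding interval, $H$ and its derivatives are moderate by (\ref{Hp}). So all models and their derivatives are moderate there. We claim that $Z\approx z\circ d$ on $G_q$ for every expression $Z$ and every fixed $q\geq1$.

This holds for $V$, and it passes to products and linear combinations. Suppose that it holds for $Z$. Put $F=Z-z\circ d$ and $F_1=\Delta Z-(\mathcal Lz)\circ d$. On $G_{q+1}$ we have $F\approx0$. By (\ref{adm}), $\Delta F\approx F_1$ and $\Delta F_1$ is moderate there. Thus, for $h=L^{-N}$,
$$|(1-h\Delta)(F+hF_1)|=|F+h(F_1-\Delta F)-h^2\Delta F_1|\leq L^Ch^2\quad\text{on }G_{q+1},$$
with $C$ independent of $N$. Let $t_0$ be either boundary value of $d$ on $G_{q+1}$. For large $N$, the function $\exp(-|d-t_0|/(2\sqrt h))$ is a supersolution of $1-h\Delta$ on $G_{q+1}$, and it is negligible on $G_q$. The maximum principle gives $|F+hF_1|\leq2L^Ch^2$ on $G_q$. Hence $|F_1|\leq3L^{C-N}$ there, which proves the claim.

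Every point of $G$ is within $2L^{-q}$ of $G_q$, and $\nabla Z$ is moderate. So $z=0$ implies $Z\approx0$ on $G$.
\vspace{2mm}

\emph{Step 4. An expression which has model zero and is homogeneous in $V$ is negligible on $\Ob$ at time $T$.}

In case (a) we have $\Ob\subset G$, so consider case (b). Let $Z$ have degree $l$ in $V$, let $x\in\Ob$, and put
$$\Phi(s)=e^{l\omega s}P_s\big(Z(T-s)\big)(x),\qquad0\leq s\leq T/2 .$$
Differentiating $\Phi$ replaces $Z$ by $(\Delta+l\omega-\partial_\tau)Z$. Every factor of a contraction is annihilated by $\Delta+\omega-\partial_\tau$. So only the cross terms of the product rule remain, in which $X_\sigma$ is applied to two different factors and summed over $\sigma$. After $k$ differentiations we have at most $C^{k+1}$ contractions. In each of them the total number of fields $X$ has increased by $2k$. Since $\prod k_i!\leq(\sum k_i)!$ and $T\geq1$, estimate (\ref{bern}) gives
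$$|\Phi^{(k)}(s)|\leq L^C\,k!\,(C/T)^k\qquad\text{for all }k\geq0 .$$
Thus $s\mapsto\Phi(Ts)$ extends to a moderate holomorphic function on a fixed complex neighbourhood of $[0,\frac12]$.

The assumption $\Delta d\leq-bd$ gives $\Delta d_+^{2k}\leq C_k-kb\,d_+^{2k}$. By the choice of $T$,
$$P_s(d_+^{2k})\leq C_k'+e^{-kbs}(\max d)^{2k}\leq C_k'+1\qquad(s\geq T/4).$$
Together with (\ref{mom}) for $d_-$, this shows that $P_s\mathbf 1_{\Sp\setminus G}(x)$ is negligible for $s\in[T/4,T/2]$. By Step 3, $\Phi$ is negligible on this interval. The two-constants theorem now gives
$$|\Phi(0)|\leq L^C\sup_{[T/4,T/2]}|\Phi|^{\vartheta}$$
with a fixed $\vartheta>0$. So $Z(T,x)=\Phi(0)$ is negligible.
\vspace{2mm}

\emph{Step 5. Conclusion.}

The functions $\Delta U+\omega U$, $|Y|^2$, $\Delta|Y|^2$ and $\dv Y$ are homogeneous expressions evaluated at time $T$. Their models vanish, since $\mathcal L\phi=-\omega\phi$ and the one-dimensional analogue of $Y$ is identically zero. So they are negligible on $\Ob$. The formula
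$$\Delta(f\nabla g)=(\Delta f)\nabla g+2\nabla_{\nabla f}\nabla g+f(\nabla\Delta g+nc\nabla g)$$
shows that $\Delta Y$ is moderate. Hence $|\nabla Y|^2=\frac12\Delta|Y|^2-\langle Y,\Delta Y\rangle\approx0$. This proves (ii).

On $\{|d|\leq\frac18\}$ the function $U-\phi\circ d$ is negligible. Its third derivatives are moderate by (i) and (\ref{SPT}). By interpolation along geodesics, its first two derivatives are negligible on $M$. So on $M$ we have $\nabla U\approx\phi'(0)\nu$ and $\nabla^2U\approx\phi''(0)\nu\otimes\nu-\phi'(0)A$. Also $\Delta U\approx-\omega\phi(0)=\phi''(0)$ there. This proves (iii).

For (iv), let $\mu=\min_{\partial D}U\geq0$. A shortest segment from a point of $D$ to $M$ meets $\partial D$, and $\phi$ increases. So $U\geq\mu-\varepsilon$ on $D\cap G$, with $\varepsilon$ negligible. This settles case (a). In case (b), enlarge $\varepsilon$ so that $|\Delta U+\omega U|\leq\varepsilon$ on $\Ob$. Fix $k$ so that $(\Delta+\omega)d^{2k}\leq-1$ on $\{d\geq L^{\gamma/2}\}$. Let $\delta\geq0$ be the least number for which $F=U-\mu+\varepsilon+\delta d^{2k}\geq0$ on $D$. If $\delta>0$, then $F$ vanishes at an interior point of $D\setminus G$, and near that point $\Delta F\leq(1+\omega)\varepsilon-\delta$. Hence $\delta\leq(1+\omega)\varepsilon$. Since $d$ is moderate on $D$, (iv) follows.
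\end{proof}

\section{The structure of the focal set}

\begin{prop}\label{tube}
Let $L$ be admissible for $\nu$. Then there is an integer $m\geq1$ such that:
\begin{enumerate}
\item[(i)] $\Ob$ is diffeomorphic to the disc bundle of a vector bundle of rank $m+1$ over a closed manifold;
\item[(ii)] on $M$ we have $\theta_i\approx\theta_1$ for $i\leq m$, and $\theta_i-\theta_1\geq L^{-C}$ for $i>m$;
\item[(iii)] for every $p\in M$ there are $p'\in M$ and a bijection $t\mapsto t'$ from the focal times of $p$ to those of $p'$ such that $t'-\theta_1(p')\approx\theta_1(p)-t$ whenever $t$ or $t'$ is moderate.
\end{enumerate}
\end{prop}

\begin{proof}
Take $U$ from Proposition \ref{heat}. Choose a negligible $\eta>0$ such that $\eta^{20}$ bounds all the negligible quantities in that proposition. The acceleration $a=\nabla_\xi\xi$ equals $Y/(2W^2)$. Hence
\begin{equation}\label{acc}
|a|+|\nabla a|+|\dv a|\leq\eta^{12}\qquad\text{on }\Ob\cap\{|\nabla U|\geq\eta\}.
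\end{equation}

\emph{Step 1. The gradient lines.}

Let $x_p(t)$ be the integral curve of $\xi$ starting at $p\in M$. Follow it up to the first time $t_*=t_*(p)$ at which $|\nabla U|=\eta$. It stays in $\Ob$, because $\xi$ points inward along $M$. Put $u(t)=U(x_p(t))$. Then $u'=|\nabla U|$ and $u''=\nabla^2U(\xi,\xi)$, and $u'''$ is moderate.

Transport the frame $\nu,e_1,\dots,e_n$ parallel along the curve. For $t\leq\min(t_*,\theta_1)$ we have $\xi=\nu+O(\eta^{11})$. The differential $J(t)$ at $p$ of the flow of $\xi$ satisfies
$$J'=(\nabla\xi)J,\qquad J''=(\nabla a)J-c(1-\xi\otimes\xi)J .$$
Its initial values are $J(0)=1$ and $J'(0)=\diag(0,-\lambda_i)+O(\eta^{12})$. Variation of constants on an interval of moderate length gives
$$J=\diag(1,j_i)+O(\eta^{10}),\qquad J'=\diag(0,j_i')+O(\eta^{10}).$$
Now $\|\nabla\xi\|\leq L^C/\eta$, so $|j_1'|\leq L^C\eta^{-1}(j_1+\eta^{10})$. On the other hand, $cj_1^2+j_1'^2=c+\lambda_1^2\geq\theta_1^{-2}$. Hence $j_i\geq j_1\geq\eta^2$. In particular $t_*<\theta_1$. From $\nabla\xi=J'J^{-1}$ and $\nabla|\nabla U|=u''\xi+u'a$ we obtain, on $[0,t_*]$,
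\begin{equation}\label{diag}
\nabla^2U=\diag(u'',q_1,\dots,q_n)+O(\eta^4),\qquad q_i(t)=-u'(t)\ct(\theta_i-t).
\end{equation}
Thus each $q_i$ is within $O(\eta^4)$ of a function with a moderate Lipschitz constant.

The function $\mathfrak h(t)=-\dv\xi(x_p(t))$ satisfies $\mathfrak h(0)\approx0$ and
$$\mathfrak h'=\mathrm{tr}\big((\nabla\xi)^2\big)+nc-\dv a .$$
The first term is the squared norm of the second fundamental form of a level set of $U$. So $\mathfrak h$ is nonnegative up to a negligible error. By (\ref{acc}) and the equation for $J''$, the norm $|J'|$ is moderate. Since $j_1\geq(\theta_1-t)/\theta_1$, we get $|\nabla\xi|\leq|J'|\,\|J^{-1}\|\leq L^C/(\theta_1-t)$. Therefore
\begin{equation}\label{trace}
\mathfrak h\leq\frac{L^C}{\theta_1-t},\qquad u''-\mathfrak hu'=\Delta U\approx-\omega u .
\end{equation}
As long as $u\leq0$, the derivative $u'$ can decrease only by a negligible amount. So at some time before $t_*$ we have $u\geq0$ and $u'\gtrsim1$. Since $u''$ is moderate, it follows that $u(t_*)\geq L^{-C}$.
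\vspace{2mm}

\emph{Step 2. The Hessian at the end of a gradient line.}

Let $z=x_p(t_*)$, $Q=\nabla^2U(z)$, $\kappa=\|Q\|$ and $\delta_i=\theta_i-t_*$. By (\ref{trace}), $|u''(t_*)|+\eta/\delta_1\geq L^{-C}$. So $\kappa\geq L^{-C}$ by (\ref{diag}). Also $d(z)\geq L^{-C}$, because $|\nabla U|\asymp1$ on $M$.

Let $y$ be a bounded tangent vector at $z$. Evaluate $Y$ at $\exp_z(\sqrt\eta\,y)$ and divide by $2\eta^{3/2}$. Taylor's formula gives
$$|Qy|^2Q^2y-\langle Q^2y,Qy\rangle Qy\approx0 .$$
If $y$ is the sum of orthonormal eigenvectors with eigenvalues $\mu_1,\mu_2$, the left side has norm $(\mu_1^2+\mu_2^2)^{1/2}|\mu_1\mu_2(\mu_1-\mu_2)|$. Taking $|\mu_1|=\kappa$, we see that every eigenvalue is $\approx0$ or $\approx\mu_1$. Since $u''(t_*)\leq0$ and $q_i(t_*)\leq\eta$, we have $\mu_1=-\kappa$. So
\begin{equation}\label{proj}
Q\approx-\kappa\Pi
\end{equation}
for a spectral projection $\Pi$ of $Q$. Each of $u''(t_*),q_1(t_*),\dots,q_n(t_*)$ is $\approx0$ or $\approx-\kappa$.

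We claim that $u''(t_*)\approx-\kappa$. Otherwise $u''(t_*)\approx0$ and $q_1(t_*)\approx-\kappa$. For $s=\sqrt\eta$ we would then have $u'(t_*-s)/s\approx0$, and so $q_1(t_*-s)\approx0$. This contradicts the Lipschitz bound. It follows that $\Pi\xi\approx\xi$. Also $u'(t_*-s)\geq\kappa s/2$ for $0\leq s\leq s_0$, where $s_0=L^{-C_0}$ and $C_0$ is large.

If $q_i(t_*)\approx-\kappa$, then $\delta_i\leq2\eta/\kappa$ is negligible. If $q_i(t_*)\approx0$ and $\delta_i\leq s_0$, then
$$|q_i(t_*-\delta_i)|\geq\tfrac12\kappa\delta_i\ct(2\delta_i)\geq\kappa/5,$$
and the Lipschitz bound forces $\delta_i\geq L^{-C}$. Let $m+1$ be the rank of $\Pi$. We have shown that
\begin{equation}\label{dich}
\delta_i\approx0\quad(i\leq m),\qquad\delta_i\geq L^{-C}\quad(i>m).
\end{equation}
Since $u''(t_*)<0$, the function $t_*$ is smooth on $M$. So $m$ does not depend on $p$. Assertion (ii) will follow once we know that $m\geq1$.
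\vspace{2mm}

\emph{Step 3. The disc bundle.}

Put $F=\{x_p(t):p\in M,\ 0\leq t<t_*(p)\}$ and $Z=\{x_p(t_*(p)):p\in M\}$. Then $F\cup Z$ is a collar $M\times[0,1]$. The hypersurface $Z$ is connected, and it is open and closed in $\{|\nabla U|=\eta\}$.

Around $z\in Z$ use the coordinates $y\mapsto\exp_z(\eta y/\kappa)$, $|y|\leq10$. By (\ref{proj}), the field $\nabla U/\eta$ differs from $\xi(z)-\Pi y$ by an error that is negligible in $C^1$. So in this ball $\{|\nabla U|=\eta\}$ is a small graph over the cylinder $|\Pi y-\xi(z)|=1$, and $\{|\nabla U|\leq\eta\}$ is the corresponding solid cylinder.

Suppose first that this graph lies in $Z$ for every $z$. This is automatic if $m\geq1$, since the cylinder is then connected. Let $R$ be the union over $z\in Z$ of the sets $\{|y|\leq3,\ |\nabla U|\leq\eta\}$. It is compact, and each of its points is within $2\eta/\kappa$ of $Z$. So $R$ is open in $\{|\nabla U|\leq\eta\}$, and it is a domain with boundary $Z$. Then $F\cup R$ is open and closed in $\Ob$. Hence $\Ob=F\cup R$, which is diffeomorphic to $R$.

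On $R$, the spectral projection $\Pi(x)$ for the $m+1$ lowest eigenvalues of $\nabla^2U(x)$ is smooth, with moderate derivative. The vector field $\mathbf v=\Pi\nabla U$ satisfies $\nabla\mathbf v\approx-\kappa\Pi$. As a section of the bundle $\mathrm{im}\,\Pi$, it is therefore transverse to zero. Its zero set is a closed submanifold $\Sigma$ of codimension $m+1$ in the interior of $R$, and $|\mathbf v|^2$ has a Morse--Bott minimum along $\Sigma$. The derivative of $|\mathbf v|^2$ along $-\mathbf v$ is at least $\kappa|\mathbf v|^2$, and $-\mathbf v$ points out of $R$ along $Z$. So $R$ is diffeomorphic to the normal disc bundle of $\Sigma$. This proves (i) if $m\geq1$.

Now suppose $m=0$. The graph has two sheets, one of which passes through $z$. The geodesic from $z$ in the direction $\xi(z)$ meets the second sheet at a point that depends continuously on $z$. So the second sheet lies in $Z$ either for all $z$ or for none. Choose $z$ to minimize $U$ on $Z$, and follow this geodesic for time $s_0$. It enters $D=\Ob\setminus F$, whose boundary is $Z$. By Taylor's formula it meets $\{|\nabla U|=\eta\}$ again only on the second sheet, and at its end $U\leq U(z)-\kappa s_0^2/5$. By Proposition \ref{heat}(iv), it has left $D$. So the second sheet lies in $Z$. The preceding paragraphs now show that $\Ob$ is the normal interval bundle of a closed hypersurface of $\Sp$. Such a hypersurface is two-sided, whereas $M$ is connected. This contradiction proves $m\geq1$.
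\vspace{2mm}

\emph{Step 4. Reflection.}

Form the difference quotient of (\ref{diag}) between $t_*-\sqrt\eta$ and $t_*$, on the span of the $e_i$ with $i>m$. Up to a negligible error this span is $\ker\Pi$. By (\ref{dich}) and $u''(t_*)\approx-\kappa$, the compression of $\nabla_\xi\nabla^2U(z)$ to $\ker\Pi$ has eigenvalues
$$\approx\kappa\ct\delta_i\approx\kappa\ct(\theta_i-\theta_1),\qquad i>m .$$
There is a point $z'=x_{p'}(t_*(p'))$ of $Z$ with coordinate $y\approx2\xi(z)$. It satisfies $\xi(z')\approx-\xi(z)$, while $\kappa$, $\Pi$ and $\nabla^3U$ change negligibly from $z$ to $z'$. So the numbers $\ct(\theta_i-\theta_1)$, $i>m$, at $p'$ are the negatives of those at $p$, up to order and negligible errors. Since $|\ct'(t)|\geq t^{-2}$ on every branch of $\ct$, this and (ii) give (iii).
\end{proof}

\section{Proof of Theorem \ref{main}}

Choose $\nu$ so that $\Lambda:=\Lambda_+\geq\Lambda_-$. Since $n\Lambda^2\geq S\geq nc$, we have $\Lambda\geq\sqrt c$ and $t_+\asymp1/\Lambda$. Lemma \ref{top} with $B=1$ gives
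\begin{equation}\label{mass}
\sum_{\lambda_i\geq\Lambda/3}\lambda_i^2\gtrsim1\quad\text{and}\quad\theta_1\lesssim t_+\quad\text{on }M .
\end{equation}
We want to apply Proposition \ref{tube} to both sides of $M$. Some care is needed, because $t_-$ may be much larger than $t_+$. This happens already for isoparametric hypersurfaces with very unequal multiplicities.

\begin{lem}\label{both}
There is a scale that is admissible for both $\nu$ and $-\nu$.
\end{lem}

\begin{proof}
\emph{Step 1. A scale $L_0$ that is admissible for $\nu$.}

Suppose that $t_+\to\infty$. Take $L_0=t_+$ and $I=[-\sqrt{t_+},\sqrt{t_+}]$. By (\ref{Hp}), $H_p'$ is holomorphic and bounded by $4$ on the disc $|t|\leq1/(4\Lambda)$. The Taylor polynomial of $H_p$ of degree $K-1$ does not depend on $p$. Since $K\to\infty$, it follows that $H_p\approx H$ on $I$. By (\ref{Hp}) and (\ref{mass}), $H_p'\gtrsim1$ on $I$ and on $[0,\theta_1(p))$. So $L_0$ is admissible, by alternative (b).

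Suppose that $t_+$ is bounded, so that $\Lambda\gtrsim1$. For every fixed continuous function $g$ on $[-1,1]$, the oscillation of $\sum_i\lambda_i^2g(\lambda_i)$ on $M$ tends to zero, by the Weierstrass theorem. Hence $\lambda_1=\Lambda+o(1)$, $\theta_1=t_++o(1)$ and $\max d=t_++o(1)$. For fixed $\delta>0$, the functions $H_p-H$ are holomorphic and bounded on a complex neighbourhood of $[-\frac12,t_+-\delta]$ of fixed width. They vanish to order $K$ at $0$. By Montel's theorem they tend to zero uniformly on the interval. This remains true if $\delta\to0$ slowly enough. With $I=[-\frac12,t_+-\delta]$, \emph{every} sufficiently slowly growing scale $L_0$ is then admissible, by alternative (a).
\vspace{2mm}

\emph{Step 2. The size of the other principal curvatures.}

Let $m$ be given by Proposition \ref{tube} for $L_0$. Then $\lambda_m\geq\Lambda/4$, and $w=\lambda_1-\lambda_m$ is negligible for $L_0$. Define $\ell$ and $\varrho$ by
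$$\frac1\ell=\max\Big(\sqrt c,\ \max_M\max_{i>m}|\lambda_i|\Big),\qquad\varrho=\frac1{\ell\Lambda}\leq1 .$$
Since $\Lambda_-\leq1/\ell$, (\ref{size}) gives $t_-\geq\pi\ell/4$.

Suppose that $\ell$ is moderate for some scale which is admissible for $\nu$ and gives the same $m$. We claim that then
\begin{equation}\label{tminus}
t_-\leq2\ell .
\end{equation}
If $1/\ell$ equals $\sqrt c$ or $\Lambda_-$, this follows from (\ref{size}). Otherwise $\lambda_{m+1}(p)=1/\ell$ for some $p$, so $\theta_{m+1}(p)\leq\ell$. By Proposition \ref{tube}(ii) and (iii), the point $p'$ has a focal time $t'$ with $-\ell\leq t'<\theta_1(p')$. This focal time must be negative, and (\ref{tminus}) follows.
\vspace{2mm}

\emph{Step 3. The case $\varrho\gtrsim1$.}

Here $\ell\asymp t_+$ is moderate for $L_0$, so $t_-\asymp t_+$. If $t_+$ is bounded, then $\Lambda_-\gtrsim1$, and the second argument of Step 1 applies to $-\nu$ as well. Any sufficiently slow scale is then admissible for both normals.

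Let $t_+\to\infty$. If $\Lambda_-\geq\sqrt c$, then $\Lambda_-\asymp\Lambda$ and Lemma \ref{top} applies to $-\nu$. If $\Lambda_-<\sqrt c$, then $1/\sqrt c\lesssim t_-$. In either case the first positive focal time for $-\nu$ is $O(t_+)$ everywhere. The first argument of Step 1 shows that $L_0$ is admissible for $-\nu$.
\vspace{2mm}

\emph{Step 4. The case $\varrho\to0$.}

We shall show that $L=\ell$ is admissible for both normals. We may assume that either $t_+\geq L^\gamma$ for some $\gamma$, or $t_+=L^{o(1)}$.

First, $w$ is negligible for $L$. If $t_+\geq L^\gamma$, this is clear, because $L_0=t_+$ and $L$ define the same negligible and moderate quantities. If $t_+=L^{o(1)}$, let $L_1=t_+$ when $t_+\to\infty$, and $L_1=\min(L_0,\log L)$ when $t_+$ is bounded. Apply Lemma \ref{width} with the scale $L_1$, the set $\mathcal I=\{1,\dots,m\}$ and $\chi(x)=(x/\lambda_1(p))^N$. It gives $w^2\leq L_1^{C_N}\varrho^{N-2}$ for every fixed $N\geq 3$. Since $L_1=L^{o(1)}$ and $\varrho=L^{-1+o(1)}$, the assertion follows.

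Both $1/\Lambda$ and $1/\varrho$ are at most $L$, so $w/\Lambda=O(\varrho^N)$ for every $N$. By (\ref{mass}) and (\ref{norm}), $m\Lambda^2\asymp1$. Hence the constant $f_N/(m\Lambda^N)$ equals $(\lambda_1/\Lambda)^N+O(\varrho^{N-2})$ at every point. Comparing with a point where $\lambda_1=\Lambda$, we get
\begin{equation}\label{const}
\lambda_i=\Lambda\big(1+O(\varrho^N)\big)\qquad\text{for }i\leq m\text{ and every fixed }N .
\end{equation}

Next we show that
\begin{equation}\label{bulk}
\sum_{i>m}(c+\lambda_i^2)\gtrsim1\quad\text{on }M .
\end{equation}
Use (\ref{id}) with $\chi=1$ and $\psi(x)=3x^2/\Lambda-2x^3/\Lambda^2$:
$$(S-nc)\sum_i\lambda_i\psi(\lambda_i)=\sum_{i,j,k}\psi[\lambda_i,\lambda_j]h_{ijk}^2 .$$
Here $\sum_i\lambda_i\psi(\lambda_i)=m\Lambda^2+o(1)$. The coefficient $\psi[\lambda_i,\lambda_j]$ is $1+o(1)$ if exactly one of $i,j$ is at most $m$, and it is $o(1)$ otherwise. At most two of the three pairs in a triple of indices are of the first kind. So the right side is at most $\frac23|\nabla A|^2+o(1)\leq\frac23+o(1)$. Also $mc\leq m\Lambda^2\varrho^2\to0$. If the sum in (\ref{bulk}) tended to zero at some points, we would have $nc\to0$, $S\to1$ and $m\Lambda^2\to1$. This would give $1\leq\frac23$. So (\ref{bulk}) holds. By (\ref{Hp}), it implies
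\begin{equation}\label{drift}
H_p'(t)\gtrsim(1+|t|/L)^{-2}.
\end{equation}

We now check that $L$ is admissible for $\nu$. If $t_+\geq L^\gamma$, keep the interval $I$ of Step 1. Suppose $t_+=L^{o(1)}$. By (\ref{const}) there is a negligible $\varepsilon>0$ with $|\theta_i-t_+|\leq\varepsilon$ for $i\leq m$. Take $I=[-\sqrt L,\,t_+-\varepsilon^{1/4}]$. Since $m$ is moderate, $\sum_{i\leq m}\ct(\theta_i-t)\approx m\ct(t_+-t)$ on $I$. The rest of $H_p(t)$ is holomorphic, with bounded derivative, on $|t|\leq L/4$. Each of its Taylor coefficients of fixed order is a constant plus a bounded linear combination of the sums
$$\sum_{i>m}\lambda_i^k\approx f_k-m\Lambda^k .$$
As $|t|\leq\sqrt L$ on $I$, we get $H_p\approx H$ on $I$. With (\ref{drift}) this gives (\ref{adm}). Moreover $\beta\approx t_+\approx\max d$. So $L$ is admissible for $\nu$, by alternative (a).

The scale $L$ gives the same $m$, because $w$ is negligible and $\theta_{m+1}\geq\pi\ell/4$. So (\ref{tminus}) holds. If $\Lambda_-<\sqrt c$, then $1/\sqrt c\lesssim L$. If $\Lambda_-\geq\sqrt c$, then $\Lambda_-\asymp1/L$, and by (\ref{const}) and (\ref{bulk}) Lemma \ref{top} applies to $-\nu$, with $\Lambda'=\Lambda_+$. In either case the first positive focal time for $-\nu$ is $O(L)$ everywhere. By (\ref{drift}), $\Delta d_-\leq-bd_-$ on $\Omega_-$. Hence $L$ is admissible for $-\nu$, by alternative (b) with the interval $-I$.
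\end{proof}

We need the following topological theorem. See also \cite[Chapter 3]{CR15}.
\vspace{2mm}

\noindent
\textbf{Theorem (M\"unzner \cite{Mun81})} \emph{Suppose that a closed connected hypersurface divides $S^{n+1}$ into two disc bundles over closed manifolds, with fibres of dimensions $m_++1$ and $m_-+1$, where $m_\pm\geq1$. Then $2n/(m_++m_-)\in\{1,2,3,4,6\}$.}
\vspace{2mm}

Let $L$ be the scale of Lemma \ref{both}, and let $m_\pm$ be the integers given by Proposition \ref{tube} for $\pm\nu$. M\"unzner's theorem yields
\begin{equation}\label{munz}
n\leq3(m_++m_-).
\end{equation}

We claim that for each fixed $k$ and each $p\in M$, the smallest positive focal times of $p$ form $k$ groups with the following properties. The groups are moderate and have negligible diameters, consecutive groups are at distance at least $1$, and their cardinalities are $m_+,m_-,m_+,\dots$. We claim the same for the negative focal times, with cardinalities $m_-,m_+,m_-,\dots$.

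For $k=1$ this is Proposition \ref{tube}(ii). By Proposition \ref{tube}(iii), the positive focal times of $p$ beyond the first group are mirror images of the negative focal times of $p'$. So the first $k$ negative groups of $p'$ give the positive groups $2,\dots,k+1$ of $p$. The distance between the first two groups is at least $t_++t_--o(1)>1$. The same argument applies to $-\nu$, and the claim follows by induction.

By (\ref{munz}), the first seven positive groups contain more than $n$ focal times. The interval $(0,\pi/\sqrt c)$ contains exactly $n$. Hence $1/c$ is moderate, and so is $n\leq1/c$. No focal time lies at distance less than $\pi/4$ from $\pi/\sqrt c$. So $\theta_1,\dots,\theta_n$ make up $g\leq6$ whole groups, whose cardinalities do not depend on $p$. Since $c\leq|\ct'|\leq2$ on $[\theta_1,\theta_n]$, the principal curvatures also form $g$ groups of negligible diameter, at mutual distance at least $c\geq L^{-C}$.

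Fix $p\in M$. Let $w$ be the largest of the $g$ diameters at $p$, and let $\mathcal I$ be the index set of a group that attains it. Choose a principal curvature $\mu_r$ at $p$ in each group, with $\mu_1$ in the group $\mathcal I$. Apply Lemma \ref{width} with
$$\chi(x)=\prod_{r=2}^g\Big(\frac{x-\mu_r}{\mu_1-\mu_r}\Big)^4 .$$
Since $n$ is moderate, the quantity $\delta$ of that lemma is at most $L^Cw^3$. Therefore
$$w^2\leq L^{C'}w^3 .$$
As $w$ is negligible, this forces $w=0$ for large $K$, at every point $p$.

So $M$ has exactly $g\leq6$ distinct principal curvatures $\mu_1,\dots,\mu_g$, with constant multiplicities $n_1,\dots,n_g$. Listed in decreasing order, they are smooth functions. As in \cite[Proposition 1.1]{TWY20}, we differentiate $f_1,\dots,f_g$ and obtain the Vandermonde system
$$\sum_{r=1}^gn_r\mu_r^{k-1}\,d\mu_r=0,\qquad k=1,\dots,g .$$
Hence every $\mu_r$ is constant, and $M_K$ is isoparametric for some large $K$. This contradicts the choice of $M_K$, and Theorem \ref{main} is proved. \qed

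\end{document}
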